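\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Exceptional Slopes for Cusps in Hyperbolic 3-Manifolds of Large Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A slope on the cusp of a one-cusped hyperbolic 3-manifold is exceptional if Dehn filling along it does not yield a hyperbolic manifold. It is proved that when the volume exceeds $10^4$,there is a single slope that intersects every exceptional slope at most once. When the volume exceeds $10^6$, there are at most five exceptional slopes. The best bound previously known for manifolds of
large volume was eight. An application is given to surgeries on knots in the 3-sphere.
\end{abstract}

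\maketitle

\section{Introduction}

In \cite{Adams1} and \cite{Adams2}, Adams bounded from below the length of the shortest curve on the boundary of a maximal cusp, and found the manifolds for which it is smallest. One reason for wanting
such bounds is that they restrict Dehn filling. A slope $\alpha$ on a one-cusped hyperbolic 3-manifold $M$ is called exceptional if the filled manifold $M(\alpha)$ is not hyperbolic, and one would like to know
how many exceptional slopes there can be and how they are arranged (see Problem 1.77 of \cite{Kirby}). There are at most ten \cite{LM}, and at most eight unless $M$ is the figure-eight knot complement
\cite{GHMTY}. Agol \cite{Agol2} proved that if the volume is sufficiently large, the intersection number $\Delta$ of two exceptional slopes is at most 5, which again allows eight of them.

Here we show that large volume forces a much more rigid arrangement. If $\vol(M)>10^4$, there is a slope $\delta$ such that $\Delta(\alpha,\delta)\le 1$ for every exceptional slope $\alpha$ (Theorem
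\ref{line}). In other words, in coordinates with $\delta=1/0$, every non-integral filling is hyperbolic. If $\vol(M)>10^6$, the integral exceptional slopes lie among four consecutive integers, so there are at most five
exceptional slopes in all (Theorem \ref{five}). Section 6 gives the consequences for knots.

Slopes that behave like $\delta$ were known to exist under topological hypotheses. They come from sutured manifold theory when there is enough homology (\cite{Gabai2}, \cite{Sch}, \cite{Lack1},
\cite{Wu}), and related slopes come from closed essential surfaces \cite{BGZ}. For a general manifold one only has a slope at distance at most two from the exceptional ones \cite{Ich}. Our observation is that large volume can take the place of homology. It provides a null-homologous
knot that hardly meets the surfaces coming from the exceptional fillings, and we apply the methods of Gabai, Scharlemann and Lackenby to its exterior. For the count, we refine both the 6-Theorem
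and the lower bound on cusp area in \cite{Agol2}, using the three largest kinds of horoballs in the cusp diagram. The use of an ordering of the group there was suggested by Mineyev's proof of the Hanna Neumann
conjecture \cite{Min}.

Note that some hypothesis on the volume is needed. By \cite{MP}, infinitely many fillings of the Berge manifold have the six exceptional slopes $\infty,-3,-2,-\frac32,-1,0$, and no slope is within distance one
of $-3$, $-\frac32$ and $0$. We have not tried to optimize the two volume bounds, and we do not determine whether five exceptional slopes can occur for arbitrarily large volume.

We now fix notation. Throughout, $M=\mathbb{H}^3/\Gamma$ is orientable, of finite volume, and has one cusp. For topological arguments we truncate the cusp and call the boundary torus $T$. On the boundary
of the maximal cusp, $\ell(\alpha)$ denotes the length of $\alpha$ and $A$ denotes the area, so that $\Delta(\alpha,\beta)A\le \ell(\alpha)\ell(\beta)$.

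The maximal cusp lifts to a packing by horoballs in the upper half-space $\{(z,h)\}$, one of which is $H_\infty=\{h\ge1\}$. An \emph{edge} is a pair of distinct horoballs of the packing, together with the
geodesic joining their centers. If the two are a distance $d$ apart, the \emph{size} of the edge is $e^{-d}$. This is the diameter of either horoball when the other is moved to $H_\infty$. A \emph{class} is a
$\Gamma$-orbit of edges; it corresponds to a pair of associated horoballs in the sense of \cite{Adams1}. We number the classes so that their sizes are $1=s_1\ge s_2\ge s_3\ge\cdots$.

We use the terminology of \cite{Gabai1} for sutured manifolds, with the usual convention that no component of a decomposing surface is a disk with boundary in $R_\pm$ and no component of its boundary
bounds a disk in $R_\pm$. Besides geometrization, we will need the following results.

\begin{lemma}\label{six}(\cite{Agol1}, \cite{Lack2}, \cite{LM}). There are at most ten exceptional slopes, and each has length at most 6.
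\end{lemma}

\begin{lemma}\label{gabai}(Step 1 of the proof of Theorem 1.8 of \cite{Gabai2}). Let $X$ be a Haken manifold bounded by two tori, one of which is $T$. Let $S$ be a connected norm-minimizing surface whose
boundary is one essential curve on the other torus. Suppose that every torus which, together with $T$, bounds a submanifold of $X-S$ is parallel to $T$. Then there is a sequence of taut sutured manifolds
$$(X,\partial X)=(N_0,\gamma_0)\leadsto(N_1,\gamma_1)\leadsto\cdots\leadsto(N_q,\gamma_q),$$
obtained by decomposing along surfaces disjoint from $T$, beginning with $S$, with the following property. The component of $N_q$ containing $T$ is $T\times[0,1]$, and $T\times\{1\}$ carries at least two sutures,
all essential and parallel.
\end{lemma}

\begin{lemma}\label{iso}(5.2 of \cite{Agol2}). If the fundamental group of a connected region $U\subset M$ has abelian image in $\Gamma$, then $\vol(U)\le\frac12\operatorname{area}(\partial U)$.
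\end{lemma}

In the next lemma, $\mathcal U(G)$ is the algebra of operators affiliated to the von Neumann algebra of $G$. It contains $\ell^2(G)$.

\begin{lemma}\label{field}(\cite{JL}, \cite{Gr}). If $G$ is locally indicable, the division closure $\mathcal D$ of $\mathbb QG$ in $\mathcal U(G)$ is a Hughes-free division ring. The group $G$ has a Conradian left
order, and the left action of $\mathbb QG$ on the space $\mathbb Q((G))$ of formal series with well-ordered support extends to an action of $\mathcal D$.
\end{lemma}

\section{Punctured Surfaces}

An \emph{$\alpha$-surface} is a map $f:(F,\partial F)\to(M,T)$ of a compact connected oriented surface with the following properties.
\begin{enumerate}
\item Every boundary curve is homotopically nontrivial in $T$.
\item If $n$ is the number of boundary curves that are multiples of $\alpha$, then $0<-\chi(F)\le n$.
\item No essential embedded arc in $F$ has image homotopic into $T$, relative to its endpoints.
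\end{enumerate}
We do not require $f$ to be injective on fundamental groups. The next lemma is essentially contained in \cite{Agol1} and \cite{Lack2}.

\begin{lemma}\label{surface} If $\alpha$ is exceptional, there is an $\alpha$-surface.
\end{lemma}

\begin{proof} Suppose first that $\pi_1M(\alpha)$ is infinite. By geometrization, either $M(\alpha)$ contains an essential sphere, or it is irreducible and has a finite cover containing an embedded incompressible torus.
Choose such a sphere or torus meeting the filling solid tori in the least number $n$ of meridian disks. What remains is an incompressible and boundary-incompressible surface in a finite cover of $M$. It has negative
Euler characteristic, since that cover is hyperbolic. Its projection to $M$ is an $\alpha$-surface.

Now suppose $\pi_1M(\alpha)$ is finite. A power of the core of the filling is null-homotopic, so there is a map of a planar surface $(F,\partial F)\to(M,T)$ for which exactly one boundary curve, called outer, is not a
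multiple of $\alpha$. Choose one with the least number $n$ of inner curves. No inner curve is trivial, since it could be capped off. Also $n\ge2$, since $T$ is incompressible and distinct elements of $\pi_1T$ are
not conjugate in $\Gamma$. This gives (1) and (2).

If (3) fails, homotope the offending arc into $T$ and cut $F$ along it. If it joins two different boundary curves, this lowers $n$. Otherwise it divides a curve $c$ into curves $c_1,c_2$ and divides $F$ into surfaces
$F_1,F_2$, each containing a boundary curve of $F$ other than $c$. If $c$ is outer, some $c_i$ is not a multiple of $\alpha$, and $F_i$ contradicts minimality. If $c$ is inner, let $F_2$ contain the outer curve. Then
$F_1$ contradicts minimality if $c_1$ is not a multiple of $\alpha$, and $F_2$ does so if it is.
\end{proof}

Choose an ideal triangulation of the interior of $F$. By (3), each of its edges lifts to a path between two distinct horoballs. Hence $f$ can be homotoped so that each triangle is mapped to an ideal geodesic triangle. We
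call such a map \emph{straight}. It induces a complete hyperbolic metric on the interior of $F$, of area $2\pi|\chi(F)|\le 2\pi n$, for which $f$ does not increase distances.

\section{A Slope Adjacent to the Exceptional Slopes}

The proof of the following lemma uses the index of a parametrizing surface from \cite{Sch}; see also \cite{Lack1}. Since our surfaces are singular, we give the details.

\begin{lemma}\label{index} Let $K$ be a knot in $M$ that is null-homologous but not null-homotopic. Then there is a slope $\delta$ with the following property. For any slope $\alpha$ and any
$\alpha$-surface $f:F\to M$ that meets $K$ transversely in $m$ points,
$$n\,\Delta(\alpha,\delta)\le|\chi(F)|+m.$$
\end{lemma}

\begin{proof} The exterior $X$ of $K$ is irreducible, since $K$ lies in no ball. Let $S\subset X$ be a Seifert surface for $K$ of least genus. Suppose a torus $T'$, together with $T$, bounds a submanifold of $X-S$. If $T'$
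were compressible in $M$, its other side would be a solid torus or would lie in a ball. That side contains $S$, so $K$ would be null-homotopic. Hence $T'$ is incompressible in $M$ and the submanifold is a product.
Thus Lemma \ref{gabai} applies. Let $\delta$ be the slope of the sutures on $T\times\{1\}$.

By a \emph{remnant} in $N_j$ we mean a compact subsurface $Q\subset F$ containing $\partial F$, together with a map $(Q,\partial Q)\to(N_j,\partial N_j)$ that agrees with $f$ on $\partial F$. We require every component
of $Q$ to meet $\partial F$. We also require every path in $Q$ with endpoints on $\partial F$ to have image homotopic in $M$ to its image under $f$. We keep $\partial Q$ in a position where it meets the annular
sutures in spanning arcs. Let $\nu(Q)$ be the number of these arcs, and set
$$\ind(Q)=\nu(Q)-2\chi(Q).$$
A connected surface with boundary has negative index only if it is a disk with $\nu=0$, and then its index is $-2$. Removing $m$ disks from $F$ gives a remnant in $N_0$ of index $2|\chi(F)|+2m$.

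We claim that a remnant in $N_j$ yields one in $N_{j+1}$ of no greater index. Let $\Sigma$ be the decomposing surface. Make the remnant transverse to $\Sigma$, so that its arcs in the annular sutures miss the arcs of
$\partial\Sigma$ there and cross each circle of $\partial\Sigma$ there once. For $j=0$, keep the curves around $K$ as meridians crossing $\partial S$ once. Among remnants in this position whose index is at most the given one, choose $Q$
to minimize first the number of points in the preimage of $\partial\Sigma$ and then the number of circles in the preimage of $\Sigma$. Cut $Q$ along the preimage of $\Sigma$. Each arc raises $\chi$ by one, and each of its two
endpoints raises $\nu$ by one, so the total index is unchanged. If no resulting component has negative index, we discard the components that miss $\partial F$, and the claim follows.

Suppose then that some component $D$ is a disk with $\nu(D)=0$. We may assume its boundary maps into $R_+(\gamma_{j+1})$, where it is null-homotopic by tautness. This surface is the union of a copy of $\Sigma$ and of
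$R_+(\gamma_j)$ cut along $\partial\Sigma$, glued along a 1-manifold $C$. By our convention on decomposing surfaces, no circle of $C$ bounds a disk in it.

If $\partial D$ misses $C$, it is a circle in the preimage of $\Sigma$ and is null-homotopic in $\Sigma$. Redefining the map near $D$ removes this circle, contradicting minimality. If $\partial D$ crosses $C$, an outermost arc
argument in the null-homotopy gives an arc $a\subset\partial D$ between consecutive crossings that is homotopic into $C$ within the part containing it. If $a$ lies in $\partial Q$, we push it across $\partial\Sigma$. If $a$ lies in
the preimage of $\Sigma$, we homotope it into $R_+(\gamma_j)$ and cut $Q$ along it. This lowers the index by 2, and it creates at most one component missing $\partial F$, which we discard at a cost of at most 2. In both cases
the preimage of $\partial\Sigma$ loses at least two points and the index does not increase. This contradiction proves the claim.

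We end with a remnant in $T\times[0,1]$. No component of it contains two curves of $\partial F$, since an embedded arc joining them would violate (3). Consider a component containing a nonzero multiple $c$ of $\alpha$. Its
other boundary curves lie on $T\times\{1\}$ and are together homologous to $-c$. So it has $\chi\le0$ and $\nu\ge2\Delta(\alpha,\delta)$. There are $n$ such components, and the others have non-negative index. Hence
$2n\Delta(\alpha,\delta)\le2|\chi(F)|+2m$.
\end{proof}

We now use the volume to find a knot for which $m$ is small.

\begin{lemma}\label{knot}(Light knots) Suppose $\vol(M)>10^4$. Let $f_i:F_i\to M$ be at most ten straight $\alpha_i$-surfaces, with corresponding numbers $n_i$. Then there is a knot that is null-homologous
but not null-homotopic, and that meets each $f_i$ transversely in fewer than $n_i$ points.
\end{lemma}

\begin{proof} Write $V=\vol(M)$. Call a point thin if some nontrivial element of $\Gamma$ moves a lift of it less than $0.05$. Since $0.1$ is a Margulis number \cite{Mey}, the thin points form tubes and a cusp neighborhood. An
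element of complex length $l+i\phi$ moves a point at distance $R$ from its axis by $d$, where
$$\sinh^2(d/2)=\sinh^2(l/2)\cosh^2R+\sin^2(\phi/2)\sinh^2R.$$
So doubling $\sinh R$ at most doubles $d$, while it multiplies the volume of a tube by four. The same holds for halving the height of a horoball. The enlarged tubes and cusp are disjoint by the Margulis property. Hence
the thin points have volume at most $V/4$.

Consider piecewise geodesic paths that cross the triangles of the $f_i$ transversely, at interior points of the triangles and away from the vertices of the path. The \emph{cost} of such a path is $\sum_i m_i/n_i$, where $m_i$ is its
number of crossings with $f_i$. By Crofton's formula, a geodesic segment of length $u$ with random initial vector crosses a surface of area $a$ an average of $ua/2V$ times. So its expected cost is at most $10\pi u/V$.

Let $\epsilon=0.025$ and $\tau=13.5+\ln(V/10^4)$. Choose $x\in M$ at random, with a lift $\tilde x$. Move along a geodesic to a random point of the ball $B$ of radius $\epsilon$ about $\tilde x$, and from there move a distance $\tau$
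in a random direction. Both segments have uniformly distributed initial vectors, so the expected cost is at most $10\pi(\tau+\epsilon)/V$. We can therefore fix a point $x$ that is not thin, for which the expected cost is at most
$\frac43$ of this bound. With probability at least $\frac12$, the path from $x$ then has cost at most
$$r=\frac{80\pi(\tau+\epsilon)}{3V}<\frac18 .$$

Let $\Omega\subset\mathbb H^3$ be the open set of endpoints of all paths from $\tilde x$ of cost at most $r$. Every $g\in\Gamma$ with $g\Omega\cap\Omega\neq\emptyset$ is represented by a loop at $x$ of cost at most $2r$. Suppose these
elements generate an abelian group $\Gamma'$. The image $\overline\Omega$ of $\Omega$ in $\mathbb H^3/\Gamma'$ injects into $M$, so it has volume at most $V$. The ball $B$ also embeds in $\mathbb H^3/\Gamma'$.

Since $\Gamma'$ is abelian, the spectrum of the Laplacian on $\mathbb H^3/\Gamma'$ lies in $[1,\infty)$ \cite{Sul}. Averaging over spheres of radius $\tau$ is the function of the Laplacian with value $\sin(\rho\tau)/(\rho\sinh\tau)$ at
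$1+\rho^2$, so its norm on $L^2$ is at most $\tau/\sinh\tau$. Pairing the indicator functions of $B$ and $\overline\Omega$ gives
$$\frac12\le\frac{\tau}{\sinh\tau}\sqrt{\frac{V}{\vol(B)}}.$$
But $\vol(B)>6.5\cdot10^{-5}$, so the right side is less than $0.46$ when $V=10^4$, and it decreases as $V$ grows.

Hence two of these elements do not commute. Their commutator is represented by a loop of cost at most $8r<1$, and a small perturbation of that loop is the desired knot.
\end{proof}

\begin{thm}\label{line} If $M$ is a one-cusped hyperbolic 3-manifold of volume greater than $10^4$, there is a slope $\delta$ such that $M(\alpha)$ is hyperbolic whenever $\Delta(\alpha,\delta)\ge2$.
\end{thm}

\begin{proof} By Lemmas \ref{six} and \ref{surface}, we can choose a straight $\alpha_i$-surface for each of the at most ten exceptional slopes $\alpha_i$. Apply Lemma \ref{index} to the knot given by Lemma \ref{knot}. This
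gives one slope $\delta$ such that $n_i\Delta(\alpha_i,\delta)<|\chi(F_i)|+n_i\le2n_i$ for all $i$.
\end{proof}

\section{Horoballs and Cusp Area}

It remains to limit how far the exceptional slopes can spread along the line of slopes adjacent to $\delta$. For this we need lower bounds on $A$. They come from the fact that when the volume is large, the edges of
large size form few cycles.

\begin{lemma}\label{pivot}(Pivots) Let $W\subset M$ be a handlebody whose fundamental group has nonabelian image in $\Gamma$. Let $X$ be its exterior, with fundamental group $G$ and universal cover $\widetilde X$. Let
$E_1,\dots,E_q$ be pairs of distinct lifts of $T$ to $\widetilde X$. Then one can assign to each translate $E$ of these pairs a pivot $p(E)\in G$, with $p(gE)=gp(E)$, so that no collection of pairs with distinct pivots forms a cycle.
\end{lemma}

\begin{proof} Since $W$ lies in no ball, $X$ is irreducible. It has nonempty boundary, so $G$ is locally indicable \cite{BRW}. An essential torus in $X$ is compressible in $M$, as $W$ does not lie in a collar of $T$. So it bounds a
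submanifold with cyclic image in $\Gamma$, which contains neither $T$ nor $W$. Take a maximal family of disjoint non-parallel essential tori, and remove the submanifolds $Y_j$ bounded by the outermost ones. The remainder $X_0$ is
irreducible and atoroidal, and it has a boundary component of genus at least two. By Thurston's theorem, $G_0=\pi_1X_0$ acts on the ball model of $\mathbb H^3$ as a Kleinian group with nonempty domain of discontinuity. In
particular, if $o$ is the origin, then $\sum_{g\in G_0}e^{-2d(o,go)}<\infty$.

Call the stabilizers in $G_0$ of the lifts of the boundary tori of $X_0$ peripheral groups. Two distinct ones generate a non-elementary group. There are countably many such pairs, so we can choose a linear function $\Phi$ on the ball
that is nonconstant on the limit set of each of these groups. Set $\phi(g)=\Phi(g^{-1}o)$. For $k\in G_0$, the function $b(k)=k\phi-\phi$ is bounded at $g$ by a constant times $e^{-d(o,go)}$, so it lies in $\ell^2(G_0)$. Thus
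$y\mapsto ky+b(k)$ defines an affine action of $G_0$ on $\mathcal U(G)$. If $\mu\ne1$, then $1-\mu$ is invertible by Lemma \ref{field}, so $\mu$ has the unique fixed point $(1-\mu)^{-1}b(\mu)\in\mathcal U(G_0)$. Each peripheral group $P$, being
abelian, therefore has a unique fixed point $x_P$.

We show, as in \cite{PT}, that $x_P\neq x_{P'}$ when $P\ne P'$. Otherwise the group $J=\langle P,P'\rangle$ fixes a point $x$, so that $b(k)=(1-k)x$ for $k\in J$. Since $J$ is not amenable, the sum of $(1-k^{-1})(1-k)$ over a finite generating
set has a bounded inverse on $\ell^2(G_0)$. This sum carries $x$ into $\ell^2(G_0)$, and hence $x\in\ell^2(G_0)$. Now $\phi+x$ is a $J$-invariant function and $x$ tends to zero at infinity. So $\Phi$ is constant on the limit set of $J$, a contradiction.

Extend the affine action to $G$ by letting $k\in\pi_1Y_j$ act as $y\mapsto k(y-x_P)+x_P$, where $P=\pi_1\partial Y_j$. Each lift $B$ of $T$ now has a point $x_B$ fixed by its stabilizer. Suppose $B\neq B'$. The path from $B$ to $B'$ in the tree dual
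to the lifts of the $\partial Y_j$ passes through distinct translates $g_i\widetilde X_0$, entering and leaving each along different boundary planes. Hence $x_{B'}-x_B=\sum g_iy_i$, where the $y_i$ are nonzero elements of $\mathcal U(G_0)$ and the cosets
$g_iG_0$ are distinct. After multiplying on the right by a common denominator for the $y_i$, the terms are nonzero elements of $\ell^2(G)$ with disjoint supports. So $x_B\ne x_{B'}$.

Finally, $\mathcal U(G)$ is a left vector space over $\mathcal D$. Choose a linear functional $\xi:\mathcal U(G)\to\mathcal D$ that does not vanish on the vector $x_{B'}-x_B$ of any of the $E_i$. To a translate $E=\{B,B'\}$ we associate the nonzero series
$\xi(x_{B'}-x_B)\cdot1\in\mathbb Q((G))$, which is defined up to sign, and we let $p(E)$ be the least element of its support. The order is left-invariant, so $p(gE)=gp(E)$. Around a cycle the series sum to zero with suitable signs, so the
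least pivot occurs at least twice.
\end{proof}

For the rest of this section, assume that
\begin{equation}\label{standing}
\vol(M)>10^6\qquad\text{and}\qquad A\le9.
\end{equation}
Let $\eta^2=10^{-5}$. We \emph{enlarge} each horoball by the distance $\ln(1/\eta)$, so that $H_\infty$ becomes $\{h\ge\eta\}$. The image $Z$ of the enlarged horoballs in $M$ has volume at most $A/2\eta^2$, and its frontier has area at most
$A/\eta^2$. Add to $Z$ any $m\le30000$ ideal triangles with vertices at centers of the packing. If every complementary component had abelian image in $\Gamma$, Lemma \ref{iso} would give
$$\vol(M)\le A/\eta^2+\pi m<10^6.$$
So there is a handlebody $W$ as in Lemma \ref{pivot} that misses $Z$ and the triangles. The enlarged horoballs and the triangles then lift to $\widetilde X$.

\begin{lemma}\label{cycles} Under (\ref{standing}), a cycle of distinct horoballs whose edges all belong to one class has more than $30000$ edges.
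\end{lemma}

\begin{proof} Otherwise, cone the cycle from one vertex to obtain a disk made of fewer than $30000$ ideal triangles, and choose $W$ to miss them. The disk lifts to $\widetilde X$. Its boundary is a cycle of distinct edges in a single
$G$-orbit. These have distinct pivots, contradicting Lemma \ref{pivot}.
\end{proof}

\begin{lemma}\label{area}(Area inequalities) Under (\ref{standing}), the following hold.
\begin{enumerate}
\item $A\ge6.28$.
\item If $s_2\ge\frac12$, then $A\ge3.824+5.054s_2$.
\item If $s_3\ge\frac56$, then $A\ge3.96+5.054s_2$.
\end{enumerate}
\end{lemma}

\begin{proof} For part $q$ we use the first $q$ classes. Their sizes are at least $\frac12$, so their geodesics project into $Z$. Choose $W$ missing $Z$, and choose lifts $E_1,\dots,E_q$ of these geodesics to $\widetilde X$, each with pivot $1$. Let $U_i$ be
the intersection of the two enlarged horoballs of $E_i$, lifted along with $E_i$, and let $U=\bigcup U_i$.

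Fix $x\in\widetilde X$. For each $g$ with $x\in gU$, select one edge $gE_i$ with $x\in gU_i$. The selected edges have distinct pivots, so they form a forest, whose vertices are enlarged horoballs containing $x$. Hence the number of such
$g$ is at most the number of enlarged horoballs containing $x$. Integrating over $X$ gives $\vol(U)\le A/2\eta^2$. Now map the $E_i$ and $U_i$ to $\mathbb H^3$, which can only lower the volume of $U$.

To a horoball $B$ with center $c$ and diameter $D$, associate the measure on $\mathbb C$ with density $f_B(z)=D^2/|z-c|^4$, and let $f_{H_\infty}=1$. These measures are natural under isometries. Let $m_i$ be the minimum of the densities of
the two horoballs of $E_i$, so that $\int m_i=2\pi s_i$. In the coordinate $y=h/\eta$, the enlargement of $B$ is $\{|z-c|^2+\eta^2y^2\le Dy\}$. So $U_i$ is contained in the set $\{y\ge m_i^{-1/2}\}$, which has volume $\pi s_i/\eta^2$. On the other hand,
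$$\vol(U_i)=2\int_\eta^{\sqrt{s_i}}\pi(s_i-h^2)\,\frac{dh}{h^3}=\frac{\pi s_i}{\eta^2}-\pi\Big(1+\ln\frac{s_i}{\eta^2}\Big).$$
The union of the larger sets has volume $\frac1{2\eta^2}\int\max_im_i$. Therefore
\begin{equation}\label{maxmin}
A\ge\int\max_im_i-6\pi\eta^2(1+\ln\eta^{-2})\ge\int\max_im_i-0.0024.
\end{equation}
Since $\int m_1=2\pi$, this proves (1).

For the other parts, move an edge of size $s$ so that its horoballs are centered at $\infty$ and $0$, the first being $H_\infty$, and write $z=\sqrt s\,e^{\sigma+i\theta}$. With respect to $d\sigma\,d\theta$, the minimum of its two densities is $se^{-2|\sigma|}$. Let $B$ be
any other horoball of the packing, with center $c=\sqrt s\,e^{\sigma_0+i\theta_0}$ and diameter $D$. Disjointness gives $D\le1$ and $sD\le|c|^2$. So the density of $B$ with respect to $d\sigma\,d\theta$ is
\begin{equation}\label{third}
\frac{D^2}{4|c|^2\big(\cosh(\sigma-\sigma_0)-\cos(\theta-\theta_0)\big)^2}\le\frac{1}{4s\big(\cosh(\sigma-\sigma_0)-\cos(\theta-\theta_0)\big)^2}.
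\end{equation}

Apply this to $E_2$, with $s=s_2$, taking for $B$ a horoball of $E_1$ that is not in $E_2$. Then $m_1\le f_B$. For fixed $\theta$, both $se^{-2|\sigma|}$ and the right side of (\ref{third}) decrease symmetrically about their centers in $\sigma$, so the
integral of their minimum is largest when $\sigma_0=0$. In that case there is symmetry under $\sigma\mapsto-\sigma$. Returning to the coordinate $z$ and using polar coordinates about $\sqrt s$, we obtain
$$\int(m_2-m_1)_+\ge2\int_{|z|<\sqrt s}\big(1-|z-\sqrt s|^{-4}\big)_+=\int_{-\pi/2}^{\pi/2}k(4s\cos^2\omega)\,d\omega,$$
where $k(x)=x+1/x-2$ for $x\ge1$ and $k(x)=0$ otherwise. The last integral is a convex function of $s$. At $s=1$ it has value $\frac{3\sqrt3}2$ and derivative $\frac{4\pi}3+\frac{\sqrt3}2$. It lies above its tangent line, so
$$\int\max(m_1,m_2)\ge\frac{2\pi}3+\sqrt3+\Big(\frac{4\pi}3+\frac{\sqrt3}2\Big)s_2\ge3.8264+5.054s_2.$$
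With (\ref{maxmin}), this proves (2).

Finally apply (\ref{third}) to $E_3$, with $s=s_3$, and to one horoball from each of $E_1$ and $E_2$ that is not in $E_3$. If $\omega$ is the angular distance from $\theta$ to the nearer of their two centers, then
$\max(m_1,m_2)\le1/(16s\sin^4(\omega/2))$. The set of $\theta$ with $\omega\ge\omega_1$ has measure at least $2\pi-4\omega_1$ for each $\omega_1\le\pi/2$. Integrate only over $|\sigma|\le\frac12\ln2$, and let $\omega_0=2\arctan\frac34$. This gives
\begin{align*}
\int\big(m_3-\max(m_1,m_2)\big)_+&\ge4\int_{\omega_0}^{\pi/2}\Big(\frac s2-\frac{\ln2}{16s\sin^4(\omega/2)}\Big)d\omega\\
&=(\pi-2\omega_0)s-\frac{32\ln2}{81s}.
\end{align*}
For $s\ge\frac56$ this exceeds $0.14$, which proves (3).
\end{proof}

\section{The Number of Exceptional Slopes}

The 6-Theorem allows all the arcs of a surface to run between tangent horoballs. Lemma \ref{cycles} shows that no single class can account for much more than a third of them, and this gives a better bound. Define
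$$\Lambda(s,t)=\frac{(st+s+t)^2}{st}.$$

\begin{lemma}\label{length}(Length inequality) Assume (\ref{standing}), and suppose that $1\ge s\ge t\ge\frac12$, with $s\ge s_2$ and $t\ge s_3$. Then every exceptional slope satisfies $\ell(\alpha)^2/4\le\Lambda(s,t)+0.003$.
\end{lemma}

\begin{proof} Let $f:F\to M$ be a straight $\alpha$-surface, and put $N=|\chi(F)|\le n$. Far out in each cusp of $F$, horocycles map into horospherical tori. Choose a horocycle at each cusp by extending this correspondence down to the level
of the maximal cusp of $M$. The chosen horocycles have total length at least $n\ell(\alpha)$.

Divide $F$ into cells according to which of these horocycles is nearest, in signed distance. Dual to the sides of the cells are at most $3N$ disjoint geodesic arcs running from cusp to cusp \cite{BE}. By property (3) of an $\alpha$-surface, each such arc $a$
determines a class of edges of $M$. Let $d_a$ be the signed distance along $a$ between the horocycles, and set $r_a=e^{-d_a/2}$. Since $f$ does not increase distances, $r_a^2$ is at most the size of that class.

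Put a cusp of $F$ at infinity in the upper half-plane, with its horocycle at height one. The side dual to $a$ is an arc of a semicircle of radius $r_a$, subtending some Euclidean angle $2\phi_a<\pi$. The region above it has area $2\phi_a$ and
width at most $2r_a\sin\phi_a$. Each side is seen twice, with the same angle. Hence
$$\sum_a\phi_a=\frac{\pi N}2\qquad\text{and}\qquad n\ell(\alpha)\le4\sum_ar_a\sin\phi_a.$$

Suppose $m$ of the arcs belong to one class. Cutting $F$ along them gives a surface of Euler characteristic $m-N$, so at least $m-N$ of its components are ideal polygons. Any two vertices of such a polygon are joined by an essential
embedded arc of $F$, so a lift of the polygon has its vertices at distinct horoballs. By Lemma \ref{cycles}, it has more than $30000$ sides. Thus $m-N\le2m/30000$, and $m\le1.0001N$.

Now let $(r_1,r_2,r_3)=(1,\sqrt s,\sqrt t)$. The Euclidean triangle with sides $1/r_i$ has opposite angles $\theta_i\le\pi/2$, because $1/t\le2\le1+1/s$. By the law of sines, $\kappa=r_i\sin\theta_i$ does not depend on $i$. The function
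$$\Psi(r)=\max_{0\le\phi\le\pi/2}(r\sin\phi-\kappa\phi)$$
is nondecreasing and takes values in $[0,1]$ for $r\le1$. Moreover $\Psi(r_i)=r_i\cos\theta_i-\kappa(\frac\pi2-\theta_i)$. The arcs in the first two classes have $r_a\le r_1$ and $r_a\le r_2$ respectively, and all others have $r_a\le r_3$. Therefore
\begin{align*}
n\ell(\alpha)&\le2\pi\kappa N+4\sum_a\Psi(r_a)\\
&\le N\Big(2\pi\kappa+4\sum_{i=1}^3\Psi(r_i)+0.0008\Big)=N\Big(4\sum_{i=1}^3r_i\cos\theta_i+0.0008\Big).
\end{align*}
By the law of cosines, $4\sum r_i\cos\theta_i=2\sqrt{\Lambda(s,t)}$. Since $N\le n$ and $\sqrt{\Lambda(s,t)}<3.2$, the lemma follows.
\end{proof}

\begin{thm}\label{five} A one-cusped hyperbolic 3-manifold of volume greater than $10^6$ has at most five exceptional slopes. They lie in a set of the form
$$\{\delta,\ \beta,\ \beta+\delta,\ \beta+2\delta,\ \beta+3\delta\},\qquad\Delta(\beta,\delta)=1,$$
and each has length less than $2\sqrt A$.
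\end{thm}

\begin{proof} Let $\alpha$ be exceptional. We first show that $\ell(\alpha)^2<4A$. If $A>9$, this follows from Lemma \ref{six}. Otherwise (\ref{standing}) holds, and by Lemma \ref{length} it suffices to find admissible $s$ and $t$ with
$\Lambda(s,t)+0.003<A$. Note that $\Lambda(s,s)=(2+s)^2$, and that $\Lambda(s,t)$ is convex in $s$ for fixed $t$. The bounds in Lemma \ref{area} are linear in $s_2$, so in each of the following four cases only the endpoints need to be checked.

If $s_2\le\frac12$, take $s=t=\frac12$. Then $\Lambda=6.25$, while $A\ge6.28$.

If $\frac12\le s_2\le\frac56$, take $s=t=s_2$. At the endpoints, $\Lambda$ is $6.25$ and $8.027\dots$, while part (2) of Lemma \ref{area} gives $6.351$ and $8.035\dots$.

If $s_3\le\frac56\le s_2$, take $s=s_2$ and $t=\frac56$. At $s_2=\frac56$ and $s_2=1$, $\Lambda$ is $8.027\dots$ and $8.533\dots$, while part (2) gives $8.035\dots$ and $8.878$.

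If $s_3\ge\frac56$, take $s=t=s_2$. At $s_2=\frac56$ and $s_2=1$, $\Lambda$ is $8.027\dots$ and $9$, while part (3) gives $8.171\dots$ and $9.014$.

It follows that any two exceptional slopes satisfy $\Delta(\alpha,\alpha')A\le\ell(\alpha)\ell(\alpha')<4A$, so their distance is at most 3. Take $\delta$ from Theorem \ref{line}, and choose coordinates with $\delta=1/0$. The exceptional slopes other than
$\delta$ are then integers, and any two of them differ by at most 3.
\end{proof}

\section{An Application}

For a knot in the 3-sphere the meridian is itself exceptional, and this leaves few possibilities for $\delta$. We use the standard coordinates, in which the meridian is $1/0$.

\begin{corollary} Let $K$ be a hyperbolic knot in $S^3$ whose complement has volume greater than $10^4$. Then either every nontrivial exceptional surgery on $K$ is integral, or there is an integer $j$ such that every one has slope $j$ or
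$j+\frac1q$ for some integer $q$. If the volume is greater than $10^6$, then $K$ has at most four nontrivial exceptional surgeries, and in the second case $|q|\le3$.
\end{corollary}

\begin{proof} By Theorem \ref{line}, $\delta$ is within distance one of the meridian, so it is either $1/0$ or an integer $j$. The slopes at distance one from $1/0$ are the integers. The nontrivial slopes at distance one from $j$ are those of the form
$j+\frac1q$. Under the stronger hypothesis, Theorem \ref{five} allows at most four exceptional slopes besides the meridian, each at distance at most 3 from it.
\end{proof}

\end{document}
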